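\documentclass[reqno]{amsart}
\usepackage{amssymb}
\newtheorem{mainresult}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{claim}{Claim}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\poly}{\operatorname{poly}}

\title{A grid theorem for packing directed paths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the acyclic grids known as fences are the only obstruction to a near-linear integral packing of directed paths. In a digraph without a large fence, any $N$ paths of bounded congestion include $N^{1-o(1)}$ disjoint ones. We also prove a Menger-type theorem for many pairs of vertex sets, with polynomial bounds, whose only obstruction is a fence joining one of the pairs. This theorem implies the polynomial directed grid theorem.
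\end{abstract}

\maketitle

\section{Introduction}

The grid theorem of Robertson and Seymour~\cite{GMV} identifies one family of graphs as the only cause of large tree-width. Theorems of this form are now known for many containment relations. Wollan~\cite{Wollan} proved one for weak immersions, and Diestel, Jacobs, Knappe and Wollan~\cite{DJKW} proved one for strong immersions. For digraphs there are the directed grid theorem of Kawarabayashi and Kreutzer~\cite{KK} and its recent counterpart for weak immersions~\cite{BHOP}.

Grids are also the standard obstruction to finding disjoint paths: they contain many paths that use no vertex more than twice but of which no two are disjoint~\cite{GVY}. In graphs there is no other obstruction, since such paths force large tree-width (compare~\cite{RW}). Here we determine the obstructions in digraphs, with near-optimal bounds.

A \emph{$(p,q)$-fence} consists of disjoint paths $L_1,\dots,L_p$, its \emph{lines}, and a sequence of disjoint paths, its \emph{links}. Each link runs from one line to another and has no inner vertex on any line, and on each line the ends of links occur in the order of the sequence. The sequence consists of $q$ \emph{rounds}, in each of which the links run
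\[
L_1\to L_2,\ \dots,\ L_{p-1}\to L_p,\quad L_p\to L_{p-1},\ \dots,\ L_2\to L_1 .
\]
A \emph{$k$-fence} is a $(k,k)$-fence. It \emph{runs from $A$ to $B$} if its lines start in $A$ and end in $B$. Fences go back to Reed, Robertson, Seymour and Thomas~\cite{RRST}. Closing each line of a $k$-fence to a cycle, by new disjoint paths, gives a \emph{cylindrical wall of order $k$}.

The bound in the directed grid theorem was non-elementary in~\cite{KK} and a tower of height $22$ in~\cite{HKMM2}. A polynomial bound appears in a recent preprint of Campos, Ibiapina, Lopes, Nogueira and Sau.

\begin{theorem}[\cite{CILNS}]\label{thm:DGT}
There is a constant $\gamma$ such that, for all $k\ge2$, every digraph of directed tree-width at least $k^\gamma$ contains a cylindrical wall of order $k$.
\end{theorem}

Directed tree-width, however, says little about paths. Fences are acyclic, so their directed tree-width is zero. The tree-width of the underlying graph is not the right measure either: an orientation of $K_{n,n}$ may have no path of length two. Our first main result shows that excluding a fence is what matters. The \emph{congestion} of a family of walks is the largest number of them that contain a common vertex.

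\begin{mainresult}\label{main:pack}
There is a constant $\gamma$ such that the following holds for all $k,c\ge 2$. If a digraph contains no $k$-fence, then every family of $N$ paths of congestion at most $c$ in it can be partitioned into at most
\[
(kc)^\gamma\, 2^{\gamma\sqrt{\log(kc)\log N}}
\]
families of disjoint paths.
\end{mainresult}

The paths are not rerouted, so they keep their ends, their lengths and any other property they were chosen for. Unlike in graphs, the bound has to grow with $N$ (Example~\ref{ex:girth}). Earlier work extracts fences from paths that intersect densely~\cite{RRST,KK,HKMM1}; the proof of Theorem~\ref{main:pack} needs each path to meet only $N^{o(1)}$ others. The converse is the classical grid example.

\begin{mainresult}\label{main:converse}
For $k\ge2$, every $k$-fence has vertices $s_1,\dots,s_k,t_1,\dots,t_k$ and a family of congestion $2$ consisting of one $s_i$--$t_i$ path for each $i$, while for $i\ne j$ each of its $s_i$--$t_i$ paths meets each of its $s_j$--$t_j$ paths.
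\end{mainresult}

Together these describe when the flow relaxation of the maximum disjoint paths problem is accurate.

\begin{corollary}\label{cor:gap}
Let $(D_n)$ be a sequence of digraphs, where $D_n$ has $n$ vertices. The largest integrality gap of the maximum disjoint paths problem on a subdigraph of $D_n$ is $n^{o(1)}$ if and only if the largest $k$ for which $D_n$ contains a $k$-fence is $n^{o(1)}$.
\end{corollary}

If we allow rerouting, then we can also prescribe where the fence starts and ends. This gives a version of Menger's theorem for many pairs.

\begin{mainresult}\label{main:rooted}
There is a constant $\gamma$ such that the following holds for all $k,K\ge2$. Suppose that a digraph contains $(kK)^\gamma$ disjoint $A_i$--$B_i$ paths for each $i=1,\dots,K$. Then it contains either disjoint paths $Q_1,\dots,Q_K$, where $Q_i$ is an $A_i$--$B_i$ path, or a $k$-fence from $A_i$ to $B_i$ for some~$i$.
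\end{mainresult}

The usual approach to such statements reroutes the $K$ linkages one after another and loses a factor each time. We reroute all of them at once. The proof of Theorem~\ref{main:rooted} uses no grid theorem, and we show that it implies Theorem~\ref{thm:DGT}. We include this deduction to show the strength of Theorem~\ref{main:rooted}, and because the proof of Theorem~\ref{main:pack} uses Theorem~\ref{thm:DGT}. We claim neither Theorem~\ref{thm:DGT} itself nor a better exponent for it.

Section~\ref{sec:cables} introduces cables, our intermediate structure. Theorem~\ref{main:converse} is proved in Section~\ref{sec:obstructions}, Theorem~\ref{main:pack} in Section~\ref{sec:excluding} and Theorem~\ref{main:rooted} in Section~\ref{sec:rooted}. Section~\ref{sec:walls} deduces Theorem~\ref{thm:DGT}.

Digraphs are finite, paths and walks are directed, and `disjoint' means vertex-disjoint. An \emph{$A$--$B$ path} is any path that starts in $A$ and ends in $B$. We write $\poly(\cdot)$ for a suitable fixed polynomial. Menger's theorem is mostly used in the following form.
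\begin{itemize}
\item[(M)] If a random walk contains each vertex with probability at most $1/w$, then the union of its possible values contains at least $w$ disjoint paths from their first vertices to their last vertices.
\end{itemize}
Given an integer function $\pi$ on the vertices, we call its fibres \emph{levels}, and we call a walk \emph{monotone} if $\pi$ never decreases along it.

\section{Fences and cables}\label{sec:cables}

The following is a weak form of the path-of-sets systems of~\cite{CC} and of the paths of well-linked sets of~\cite{HKMM1}.

\begin{definition}
A \emph{$(w,m)$-cable} is a digraph with a vertex partition into \emph{stages} $V_1,\dots,V_m$ and with $w$ disjoint paths, its \emph{lines}, as follows. Each line consists of non-empty subpaths in $V_1,\dots,V_m$, in this order; their first and last vertices are the \emph{entries} and \emph{exits} of the stages. All edges between different stages lie on lines. Within each stage, every entry reaches every exit.
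\end{definition}

A $(p,q)$-fence is a $(p,q)$-cable whose stages are its rounds. Every cable has the following property.
\begin{itemize}
\item[(R)] Any $p$ consecutive stages contain $p$ disjoint paths from any $p$ entries of the first to any $p$ exits of the last.
\end{itemize}
Indeed, fewer than $p$ vertices miss one of the stages, the line of one of the entries and the line of one of the exits.

The next proof uses the alternative between long bare paths and many leaves, as in~\cite{LS,CC}. We take it from~\cite[Lemma~20]{MW}: a connected simple graph without a $K_{1,s}$ minor becomes a disjoint union of paths after deleting at most $4s$ vertices.

\begin{lemma}\label{lem:fence}
For every $k\ge2$ there are $w,m\le\poly(k)$ such that every $(w,m)$-cable contains a $k$-fence from the first to the last vertices of its lines.
\end{lemma}

\begin{proof}
For a stage $V_s$ let $D_s$ be the digraph on the set of lines with an arc $xy$ whenever the stage contains a path from $x$ to $y$ with no inner vertex on a line. It is strongly connected. We trace the lines of the fence by $k$ tokens that travel along distinct lines of the cable. In stage $s$ we may use one arc $xy$ of $D_s$ with a token on $x$. If $y$ is free, the token can move to $y$. If $y$ is occupied, we can record a link between the two tokens.

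Mark \emph{blocks} of $4k^3$ consecutive stages, with $k$ further stages before, between and after them. For each block let $U$ be the simple graph underlying the union of its digraphs $D_s$. Put $h:=k(k+1)$.

Suppose first that some $U$ has no $K_{1,k+1}$ minor. Its degrees are at most $k$. Deleting the vertices given by~\cite{MW} and their neighbours leaves $O(k^2)$ paths. So for a suitable $w=O(k^2h)$ there is a path $z_{-h}\dots z_h$ whose inner vertices have degree $2$ in $U$. Each $D_s$ of the block contains one of the directed paths $z_{-h}\dots z_0$ and $z_h\dots z_0$. Hence $2k^3$ of them contain a common path $y_1\dots y_h$, and we use only these stages. Keep the tokens $1,\dots,k$ on consecutive lines $y_{a+1},\dots,y_{a+k}$, starting with $a=0$. A link from token $i$ to token $i+1$ takes one stage. For a link from $i+1$ to $i$, move the tokens $k,k-1,\dots,1$ forward by one line in $k$ successive stages. The part of $y_{a+i+1}$ between the departure of token $i+1$ and the arrival of token $i$ is the link. There are enough lines and stages for all links of a $k$-fence.

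Suppose now that every $U$ contains a tree with leaves $z_0,\dots,z_k$. We show that every placement of the labelled tokens can be turned into every other within $O(k^3w)$ blocks. This suffices, as we can then put any two tokens on the ends of an arc whenever we need a link.

Fix an initial placement. For a set $S$ of $k$ lines let $X(S)$ and $X^+(S)$ be the sets of placements onto $S$ that can be reached just before and just after a given block. Let $a$ be the largest number of placements onto one set that can be reached just after the previous block. By~(R), $|X(S)|\ge a$ for all $S$. Put $\delta:=1/(7kw)$, and suppose that $a\le k!/2$ and $|X^+(S)|\le(1+\delta)a$ for all $S$.

If moving one token along an arc available in the block turns $S$ into $S'$, and $\varphi$ is the induced bijection of placements, then both $\varphi X(S)$ and $X(S')$ lie in $X^+(S')$. So $|\varphi X(S)\mathbin\triangle X(S')|\le2\delta a$. This inequality is symmetric, so it holds for moves in either direction along edges of $U$. Every permutation $g$ of $S=\{z_1,\dots,z_k\}$ is a product of at most $3kw$ such moves, using $z_0$ as a spare place. Thus $|gX(S)\mathbin\triangle X(S)|\le6a/7$. But the average over all $g$ is $2|X(S)|(1-|X(S)|/k!)\ge(1-\delta)a$, a contradiction.

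So $a$ grows by a factor of $1+\delta$ per block until it exceeds $k!/2$. The same holds backwards from the desired final placement. By~(R) we can join the two sets of lines so obtained, and then the two sets of placements intersect.
\end{proof}

\section{Fences are obstructions}\label{sec:obstructions}

\begin{proof}[Proof of Theorem~\ref{main:converse}]
Let $s_i$ be the first vertex of the first link of round $i$, and let $t_i$ be the last vertex of $L_i$. The $i$th path descends to $L_i$ along the links of round $i$ and then follows $L_i$. These paths have congestion $2$. Draw the fence in the plane with horizontal lines and vertical links. Then $s_1,\dots,s_k,t_1,\dots,t_k$ lie on the outer face in this cyclic order, which gives the second assertion.
\end{proof}

Without fences the obstruction becomes small, but it does not disappear.

\begin{example}\label{ex:girth}
For every $r$ there is a digraph without a $2$-fence which has a family of paths of congestion $2$ that cannot be partitioned into $r$ families of disjoint paths.
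\end{example}

\begin{proof}
By~\cite{Bollobas} there are $\Delta$ and a connected graph $G$ of maximum degree at most $\Delta$, girth greater than $2\Delta$ and chromatic number greater than $r$. Colour its edges properly with $1,\dots,\Delta+1$. For $v\in V(G)$ let $P_v$ be a path whose vertices are the edges at $v$, in increasing order of colour. The intersection graph of the $P_v$ is $G$. Paths in their union have length at most $\Delta$. A $2$-fence contains two different paths with the same ends, and these would give a cycle of length at most $2\Delta$ in $G$.
\end{proof}

We do not know whether the dependence on $N$ in Theorem~\ref{main:pack} can be made polylogarithmic.

\section{Excluding fences}\label{sec:excluding}

\subsection{Cables from transversals}

Let $\cP$ be a family of paths. A \emph{$t$-transversal} of $\cP$ is a walk together with $t$ distinct paths of $\cP$ and, for each of these, a \emph{contact}: a vertex it shares with the walk. The contacts are numbered $1,\dots,t$ in an order in which the walk visits them.

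\begin{lemma}\label{lem:cable}
Let $w,m\ge2$ and $C,j\ge1$ be integers, and put $L:=(4Cwm)^j$. Let $\cP$ be a non-empty family of monotone paths of congestion at most $C$, and let $t\ge L^8|\cP|^{1/j}$. Suppose that finitely many monotone $t$-transversals have positive rational weights such that
\begin{enumerate}
\item the transversals containing any one vertex have total weight at most $C$;
\item the contacts of any one path of $\cP$ in any one level have total weight at most $t$;
\item the total weight is at least $12L|\cP|$.
\end{enumerate}
Then there is a $(w,m)$-cable whose lines run from first vertices to last vertices of paths in $\cP$.
\end{lemma}

\begin{proof}
We may assume equality in~(3) and, by making copies, that all weights equal $1/q$ for an integer $q$. Put $g:=2Cw$, $n:=2gm$ and $t':=\lfloor t/4L\rfloor$. Then $L=n^j$.

List the contacts of each path of $\cP$ in their order along it, and cut the list into \emph{states} of $qt$ contacts each, the last possibly shorter. We locate a state at its first contact. The set $\Sigma$ of states satisfies $12L|\cP|\le|\Sigma|\le13L|\cP|$.

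A \emph{step} from a state $x$ is the following walk, if it exists. Follow the path of $x$ to one of the contacts in $x$. Follow the corresponding transversal forward by $b$ contacts, where $1\le b\le t'$, to a contact in some state $x'$. Then follow the path of $x'$ to the second state after $x'$. Steps are monotone, and by~(2) they end in a higher level than they start in. Give each step the weight $1/(qtt')$, and each sequence of consecutive steps the product of their weights. Let $T(x,y)$ be the total weight of the steps from $x$ to $y$. Counting gives the following.
\begin{itemize}
\item[(a)] All row and column sums of $T$ are at most $1$.
\item[(b)] The steps from a given state to the states of a given path have weight at most $1/t'$.
\item[(c)] The steps containing a vertex $v$ have weight at most $6C$.
\item[(d)] If $v$ is not on the path of $x$, then the steps from $x$ that contain $v$ have weight at most $2C/t'$, and so have the steps to $x$ that contain $v$.
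\end{itemize}
For~(c), the middle parts of steps contribute at most $C$. On each path through $v$, condition~(2) leaves at most two states $x$ for first parts and three states $x'$ for last parts. For~(d), the middle parts contribute at most $C/t$, and the parts on the other path at most $C/t'$.

The row sums of $T$ fall short of $1$ by at most $3|\cP|+|\Sigma|t'/t$ in total. Here $|\cP|$ accounts for short states, $2|\cP|$ for arrivals in the last two states of a path, and the last term for running off the end of a transversal. By~(a) the entries of $T^L$ therefore sum to at least $|\Sigma|/2$. Let $p(r)$ be the largest entry of $T^r$. It is non-increasing, $p(1)\le1/t'$, and $p(L)\ge1/(26L|\cP|)$. So some $r\in\{1,n,\dots,n^{j-1}\}$ satisfies
\[
p(nr)\ge p(r)/u,\qquad\text{where } u:=(26L|\cP|)^{1/j}.
\]
Our assumption on $t$ gives $t'>2n^2u$ and $t'\ge12nuCLg$.

Choose states $x_0,x_n$ with $T^{nr}(x_0,x_n)=p(nr)$. For a sequence of $nr$ steps between them let $x_i$ be the state after $ir$ steps. By~(a), the sequences with $T^{gr}(x_i,x_{i+g})<p(nr)/2n$ for some $i$ have weight at most $p(nr)/2$. By~(a) and~(b), those in which two of $x_0,\dots,x_{n-1}$ belong to the same path have weight at most $n^2p(r)/t'<p(nr)/2$. Fix a sequence of neither kind, and call it the \emph{spine}.

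A \emph{bridge} from $x_i$ to $x_{i+g}$ is a random sequence of $gr$ steps between them, chosen with probability proportional to its weight. Let $v$ be on neither of the paths of these two states. The sequences whose $s$th step contains $v$ have weight at most $6Cp(r)/t'$. For the first and the last step this follows from~(d). For the others,~(c) gives the bound $6C\,p(s-1)\,p(gr-s)$, and one of $s-1$ and $gr-s$ is at least $r$. So the bridge contains $v$ with probability at most $12nuCL/t'\le1/g$.

Now choose $\tau\in\{0,\dots,g-1\}$ uniformly at random. Follow the path of $x_\tau$ from its first vertex to $x_\tau$, then bridges through $x_{\tau+g},\dots,x_{\tau+(2m-1)g}$, and then the path of this last state to its end. A vertex lies on the paths of at most $C$ of $x_0,\dots,x_{n-1}$. So this monotone walk contains it with probability at most $(C+1)/g\le1/w$. The $w$ disjoint paths given by~(M) will be the lines.

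Split the vertices into $m$ stages at the values $\pi(x_{2g}),\pi(x_{4g}),\dots,\pi(x_{2g(m-1)})$, so that each stage contains $2g$ consecutive states among $x_0,\dots,x_{n-1}$. Each of our walks visits one of the first $g$ and one of the last $g$ of these. A line enters a stage where one of the walks enters it, and leaves it where one of them leaves it. Hence every entry reaches every exit within the stage, by way of the spine.
\end{proof}

\subsection{Proof of Theorem~\ref{main:pack}}

\begin{proof}[Proof of Theorem~\ref{main:pack}]
Let $D$ have no $k$-fence. There is a $b\le\poly(k)$ such that, for every vertex-weighted subdigraph of $D$, we can delete at most $b$ vertices so that each remaining strong component has at most half the total weight. Indeed, otherwise the heavy components form a haven of order $b$. Then the directed tree-width is at least $b-1$ by~\cite{JRST}, and Theorem~\ref{thm:DGT} gives a cylindrical wall of order $k$, which contains a $k$-fence.

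Assume $N\ge2$, take $w,m$ from Lemma~\ref{lem:fence}, and put
\[
j:=\Big\lceil\sqrt{\log N/\log(kc)}\Big\rceil,\quad L:=(8cwm)^j,\quad
t:=1000\,bc\,L^8\big\lceil(2N^2)^{1/j}\big\rceil .
\]
We show that any $N_0\le N$ of our paths form at most $52LtN_0$ intersecting pairs. Colouring their intersection graph greedily then proves the theorem.

Let $E$ be the number of intersecting pairs. Assign to each pair one of its common vertices, and weight each vertex by the number of pairs assigned to it. While some strong component has weight greater than $z:=t^2/8$, split it by deleting at most $b$ of its vertices. The components split in this way whose weight lies in $(2^iz,2^{i+1}z]$ are disjoint. So the set $S$ of deleted vertices satisfies $|S|\le2bE/z=16bE/t^2$. Let $\pi$ number the strong components of $D-S$ in a topological order, so that all walks in $D-S$ are monotone. Let $\cP$ be the family of maximal subpaths of our paths in $D-S$. Then $|\cP|\le N_0+c|S|\le2N^2$.

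Discard the at most $c^2|S|\le E/4$ pairs assigned to $S$. Call a path \emph{heavy} in a strong component of $D-S$ if it belongs to more than $t$ of the pairs assigned to that component. A component of weight $e\le z$ has at most $2e/t$ heavy paths, and these form at most $2e^2/t^2\le e/4$ of its pairs. Discard these pairs too.

At least $E/2$ pairs remain. In each, choose a path that is not heavy in the component concerned, and say that the other path \emph{carries} the pair. Divide the pairs carried along each member of $\cP$ into consecutive groups of $t$, with a remainder of fewer than $t$. Each group spans a $t$-transversal of $\cP$, and we give it weight $1$. Condition~(1) of Lemma~\ref{lem:cable} holds with $C=2c$, since $t>c$. Condition~(2) holds by the choice of the carriers. There are at least $E/2t-|\cP|$ transversals. By Lemma~\ref{lem:fence} condition~(3) must fail, so
\[
E\le26Lt|\cP|\le26LtN_0+416LbcE/t\le26LtN_0+E/2 .\qedhere
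\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gap}]
By Theorem~\ref{main:converse}, a $k$-fence has gap at least $k/2$. Conversely, standard randomised rounding turns a fractional solution of value $\nu\le n$ into $\Omega(\nu)$ paths for distinct pairs, of congestion $O(\log n)$. Apply Theorem~\ref{main:pack} to these.
\end{proof}

\section{Excluding rooted fences}\label{sec:rooted}

This section proves Theorem~\ref{main:rooted}. We shorten the $K$ linkages simultaneously, in a suitable measure, until random members of them are disjoint.

\subsection{Potentials}

A \emph{bundle} is a set of edge-disjoint paths with distinct first vertices and distinct last vertices. We need two standard facts about flows.

\begin{lemma}\label{lem:potential}
Let $\cL$ be a bundle in a digraph $G$.
\begin{enumerate}
\item There is a function $\pi$ such that the paths of $\cL$ are monotone and no other edge increases $\pi$. If an edge $e$ does not increase $\pi$, then $G-e$ contains a bundle with the same first and last vertices as $\cL$.
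\item Let $F\subseteq E(G)$ and let $\Lambda\ge1$ be an integer. There are a bundle $\cL'$ of size at least $|\cL|-|F|/\Lambda$ from first vertices to last vertices of $\cL$ and a function $\pi\colon V(G)\to\{0,\dots,\Lambda\}$ such that $\pi(v)-\pi(u)\ge\mathbf 1_F(uv)$ for all edges $uv$ of $\cL'$, and $\pi(v)-\pi(u)\le\mathbf 1_F(uv)$ for all other edges.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Reverse the edges of $\cL$, and number the strong components of the resulting digraph so that none of its edges goes up. An edge of $\cL$ within a level lies on a cycle of this digraph, along which we can reroute the flow.

(2) Add a source and a sink, joined to the first and last vertices of $\cL$. Give all edges capacity $1$ and cost $\mathbf 1_F$. Add an edge of infinite capacity and cost $-\Lambda$ from the sink to the source. Take an integral circulation of minimum cost with no cycle in $G$, and let $\cL'$ consist of its paths. Comparing costs with $\cL$ gives the bound on $|\cL'|$. If $\cL'$ is empty, put $\pi=0$. Otherwise take optimal integral dual potentials with value $0$ at the source, and hence $\Lambda$ at the sink, and truncate them to $[0,\Lambda]$. This changes no value on $\cL'$.
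\end{proof}

\subsection{Proof of Theorem~\ref{main:rooted}}

\begin{proof}[Proof of Theorem~\ref{main:rooted}]
Take $w,m$ from Lemma~\ref{lem:fence}. We may assume that no $(w,m)$-cable has all its lines running from some $A_i$ to $B_i$. Put
\[
L:=(8Kwm)^{10},\quad t_0:=L^9,\quad N:=t^5,\quad W:=t^{9/4},\quad s:=\lceil c_0t_0\log t\rceil .
\]
Here $c_0$ is an absolute constant determined by Claim~\ref{cl:start}, and $t\le\poly(k,K)$ is a fourth power with $t^{1/4}\ge10^5sK^3L$. We may assume that our digraph is the union of $N$ disjoint $A_i$--$B_i$ paths for each $i$. Its in- and outdegrees are at most $K$, so all bundles have congestion at most $2K$. We apply Lemma~\ref{lem:cable} with $C=2K$ and $j=10$ throughout.

A \emph{system} $\cL$ consists of bundles $\cL_1,\dots,\cL_K$, where $\cL_i$ is a set of at most $N$ paths from $A_i$ to $B_i$. Let $G$ be its union. For $U\subseteq V(G)$ let $\partial(U)$ be the number of edges of $G$ with exactly one end in $U$, plus the number of vertices in $U$ at which a path of the system starts. A path in $G$ is \emph{fat} if $\partial(U)>W$ for every set $U$ containing it. Single vertices are not fat. Let $f(\cL)$ be the least size of a set $F$ of edges that meets every fat path. We use three observations.
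\begin{itemize}
\item[(F1)] A path that is not fat meets at most $W$ paths of each $\cL_i$.
\item[(F2)] If $F$ is minimum, then a path that is not fat has at most $W$ edges in $F$. Otherwise we could replace the edges of $F$ inside a witnessing set $U$ by the edges with one end in $U$.
\item[(F3)] Let $\cL'$ be a system in $G$ whose first vertices are first vertices of $\cL$. Paths that are fat for $\cL'$ are fat for $\cL$. So $f(\cL')$ is at most the number of edges of $F$ used by $\cL'$.
\end{itemize}

\begin{claim}\label{cl:start}
There is a system whose bundles all have size $N$ and for which $f(\cL)\le N^{O(t_0)}\le 2^s$.
\end{claim}

\begin{proof}
Choose a system with bundles of size $N$ whose union $G$ has as few edges as possible. Let $\pi_i$ be given by Lemma~\ref{lem:potential}(1) for $\cL_i$, and call an edge \emph{$i$-steep} if it increases $\pi_i$. By minimality, every edge is $i$-steep for some $i$. At most $N$ edges cross a given threshold of $\pi_i$ upwards, so the paths of the system cross it at most $3KN$ times in total.

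Fix $i$. We first find a set $E_i$ of $N^{O(t_0)}$ edges such that
\begin{itemize}
\item[($*$)] in each weak component of $G-E_i$, the $i$-steep edges lie on fewer than $t_0$ paths of $\cL_i$.
\end{itemize}
Going through the levels of $\pi_i$ in increasing order, repeatedly cut off a shortest interval of levels that contains a walk meeting $t_0$ paths of $\cL_i$. This happens fewer than $12Lt_0N^{t_0}$ times. Otherwise $12Lt_0$ of these disjoint walks meet the same $t_0$ paths, and Lemma~\ref{lem:cable} gives a cable when we merge each interval into one level. Split the last level off each interval. The vertices are now divided into $N^{O(t_0)}$ parts, each of which is a single level or contains no walk meeting $t_0$ paths of $\cL_i$. Put all edges between different parts into $E_i$.

In a part of the second kind, let $g(v)$ be the largest number of paths of $\cL_i$ met by a walk in the part that ends at $v$. This function never decreases along an edge. Put the edges that increase it into $E_i$. In what is left of the part, $v$ reaches only paths of $\cL_i$ that its optimal walk has met, and so fewer than $t_0$. Put into $E_i$ also the edges along which this set of reachable paths shrinks. In each of the two operations, any path loses at most $t_0$ edges. Since the part is covered by $O(KN)$ paths, $E_i$ has the required size. On each remaining weak component the set of reachable paths is constant, which proves~($*$).

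Let $X$ consist of the ends of the edges in $\bigcup_iE_i$ and the first vertices of the system. For each $i$ divide the integers into \emph{cells}: the singletons in $\pi_i(X)$, and the maximal intervals avoiding $\pi_i(X)$. Let $F$ consist of the edges incident with $X$ and the edges whose ends lie in different cells for some $i$. Then $|F|\le N^{O(t_0)}$. It remains to show that $\partial(U)\le W$ for each weak component $U$ of $G-F$. This is clear for the single vertices of $X$.

Any other $U$ lies, with all its incident edges, in one weak component $Z$ of $G-\bigcup_iE_i$. For each $i$ the set $\pi_i(U)$ lies in one cell $I_i$. Let $e$ have exactly one end in $U$. For some $i$ it is $i$-steep, and by~($*$) it lies on one of fewer than $t_0$ paths $P\in\cL_i$. Let $P'$ be the subpath of $P$ on which $\pi_i\in I_i$. Either $e$ is one of the two edges of $P$ next to $P'$, or $e$ lies on $P'$. In the second case $I_i$ is not a singleton, so $P'$ avoids $X$ and lies in $Z$. Moreover, $e$ crosses one of the $2K$ thresholds bounding the cells $I_1,\dots,I_K$. By~($*$), fewer than $t_0$ edges of $Z$ cross such a threshold upwards, so $P'$ crosses it fewer than $2t_0$ times. Hence $\partial(U)\le Kt_0(2+4Kt_0)\le W$.
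\end{proof}

Given a system and a set $Z\subseteq V(G)$, call the maximal subpaths in $Z$ of the paths of the system the \emph{pieces} of $Z$. The next proof is a region-growing argument.

\begin{claim}\label{cl:transversals}
Let $Z$ have $b$ pieces, and let $\cS$ be a family of fat paths in $G[Z]$. There are rational weights on $t$-transversals of $\cS$ in $G[Z]$, of total at least $|\cS|/4-4Kt^2b/W$, such that each edge carries weight at most $1$ and each member of $\cS$ has contacts of weight at most $t$.
\end{claim}

\begin{proof}
It suffices to consider transversals that follow a path between consecutive contacts, so this is a finite linear program. We count repeated traversals of an edge with multiplicity. Let $\nu$ be the optimum, and assume $\nu<|\cS|/4$. By duality there are $\lambda(e),\lambda(S)\ge0$ with $\sum_e\lambda(e)+t\sum_S\lambda(S)=\nu$ such that the $\lambda$-length of each transversal and the values of its $t$ paths add up to at least $1$. Discard the at most $2\nu$ members with $\lambda(S)\ge1/2t$; at least half of $\cS$ remains. With edge lengths $\ell:=4t\lambda$, a walk meeting $a\ge t$ remaining members has length at least $2t\lfloor a/t\rfloor>a$.

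Let $g(v)$ be the maximum, over the walks in $G[Z]$ ending at $v$, of the number of remaining members met minus the length. An optimal walk meets fewer than $t$ of them, and $0\le g<t$. The lengths $\ell'(uv):=\ell(uv)+g(v)-g(u)$ are non-negative. Summing along the pieces gives $\sum_e\ell'(e)\le4tK\nu+tb$. If the optimal walk to $v$ misses a remaining member $S$, then extending it shows that every path from $v$ to $S$ has $\ell'$-length at least $1$.

Choose $\rho\in[0,1)$ uniformly at random. For each remaining $S$ let $U_S$ be the set of vertices with a path of $\ell'$-length at most $\rho$ to $S$ in $G[Z]$. Each vertex can lie in fewer than $t$ of these sets. So the expected number of them that an edge $e$ enters is at most $t\ell'(e)$. Now $\partial(U_S)$ is at most twice the number of pieces of $U_S$. Each of those starts a piece of $Z$ or follows an edge of $G[Z]$ entering $U_S$. Since $S$ is fat,
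\[
W|\cS|/2\le2Kt(4tK\nu+tb)+2tb\le2K^2t^2|\cS|+4Kt^2b .
\]
As $W\ge8K^2t^2$, we get $|\cS|/4-4Kt^2b/W\le0\le\nu$.
\end{proof}

\begin{claim}\label{cl:halve}
If $f(\cL)>Nt^{5/2}$, then there is a system $\cL'$ with $f(\cL')\le f(\cL)/2$ and $|\cL'_i|\ge|\cL_i|-N/2s$ for all $i$.
\end{claim}

\begin{proof}
Let $F$ be a set of $f:=f(\cL)$ edges meeting all fat paths, and put $h:=36sKW$. Choose an integer $M$ so that $\Lambda:=Mh$ lies between $2sf/N$ and $3sf/N$. Then $M\ge t^{1/4}/18K\ge1200sKL$. Apply Lemma~\ref{lem:potential}(2) to each $\cL_i$ in $G$. The resulting bundles $\cL_i'$ are large enough. By~(F3) we are done unless one of them, $\cP$ say, uses more than $f/2K$ edges of $F$. Assume this, and let $\pi$ be its potential.

Cut $\{0,\dots,\Lambda\}$ just below the $M$ positive values in one residue class modulo $h$. This divides $V(G)$ into $M+1$ \emph{slabs}. An edge outside $\cP$ that increases $\pi$ lies in $F$ and increases it by $1$. So for a suitable class there are at most $NM+f/h\le2NM$ pairs of an edge and a cut that it crosses upwards. The paths of $\cL$ then cross the cuts at most $2KNM$ times upwards and $3KNM$ times downwards. Thus the slabs have at most $6KNM$ pieces in total.

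Call the non-empty intersections of the paths of $\cP$ with the slabs \emph{sections}. By~(F2), at most $3NMW\le f/4K$ edges of $F$ on $\cP$ lie between slabs or in sections that are not fat. A section has at most $h$ edges in $F$. So there are at least $f/4Kh\ge NM/12sK$ fat sections. Applying Claim~\ref{cl:transversals} to the fat sections in each slab gives transversals of $\cP$ of total weight at least
\[
\frac{NM}{48sK}-\frac{24K^2t^2NM}{W}\ \ge\ \frac{NM}{100sK}\ \ge\ 12LN .
\]
Since $t>2K$, no transversal is a single vertex, so each vertex carries weight at most $2K$. Also $t\ge L^8N^{1/10}$. With the slabs as levels, Lemma~\ref{lem:cable} gives a cable, contrary to our assumption.
\end{proof}

Start with Claim~\ref{cl:start} and apply Claim~\ref{cl:halve} at most $s$ times. We obtain a system with $f(\cL)\le Nt^{5/2}$ whose bundles have size at least $N/2$. Choose $Q_i\in\cL_i$ uniformly and independently. On average, a minimum set $F$ cuts $Q_i$ into at most $3t^{5/2}$ paths, none of which is fat. By~(F1), $Q_i$ meets any given other $Q_{i'}$ with probability at most $6t^{5/2}W/N=6t^{-1/4}<1/K^2$. So for some choice the $Q_i$ are disjoint.
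\end{proof}

\section{From rooted fences to cylindrical walls}\label{sec:walls}

We now deduce Theorem~\ref{thm:DGT} from Theorem~\ref{main:rooted}. Throughout this section $D$ is a digraph without a cylindrical wall of order $k\ge2$. A \emph{return walk} of a fence runs from the last vertex of a line to the first vertex of a line. It is \emph{clean} if none of its inner vertices lies in the fence.

\begin{lemma}\label{lem:close}
No fence in $D$ with at least $5k$ rounds has $20k^2$ clean return walks of congestion at most $5$.
\end{lemma}

\begin{proof}
Otherwise~(M) gives $4k^2$ disjoint clean return paths. By the Erd\H os--Szekeres theorem, $2k$ of them preserve or reverse the order of the lines. Use~(R) in the first and the last $2k$ rounds to connect them to the lines $L_1,\dots,L_{2k}$ of the rounds in between. By planarity these connections preserve the order. So in the rounds in between, $L_1,\dots,L_k$ lie on $k$ disjoint cycles. With the links between them, these contain a cylindrical wall of order $k$.
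\end{proof}

A \emph{junction} for a subdigraph $H$ is a subdigraph $Z$ disjoint from $H$, with some edges from $H$ to $Z$ and some from $Z$ to $H$, such that every head of the former reaches every tail of the latter in $Z$. Let $B_Z$ and $A_Z$ be the sets of ends in $H$ of the former and the latter edges, respectively.

\begin{lemma}\label{lem:junction}
Suppose that $H\subseteq D$ has $4k^2$ disjoint junctions, and that it contains $\poly(k,r)$ disjoint $A_Z$--$B_{Z'}$ paths for any two of them. Then $H$ contains an $r$-fence from some $A_Z$ to some $B_{Z'}$.
\end{lemma}

\begin{proof}
A cylindrical wall of order $k$ is a subdivision of a cubic digraph with fewer than $4k^2$ vertices. Assign a junction to each vertex, and apply Theorem~\ref{main:rooted} in $H$ with one pair $(A_Z,B_{Z'})$ for each edge. Disjoint paths for all pairs could be completed to a wall by an in-tree or an out-tree in each junction.
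\end{proof}

\subsection{A fence with return paths}

A set $X$ of vertices is \emph{well-linked} if there are $|A|$ disjoint $A$--$B$ paths for all $A,B\subseteq X$ with $|A|=|B|$. We use two known results. First, a digraph of directed tree-width $n$ has a well-linked set of size $\Omega(n)$~\cite{Reed}. Second, suppose that each bisection of an $n$-set is assigned a perfect matching across it. Then there are $O(\log^2n)$ bisections whose matchings together have at least $|Z|/2$ edges leaving each set $Z$ with $|Z|\le n/2$~\cite{KRV}. The passage to an Eulerian digraph below follows~\cite{CEP}.

\begin{lemma}\label{lem:first}
Let $r\ge k$ be sufficiently large. If $D$ has directed tree-width at least $\poly(r)$, then it contains an $r$-fence with at least $\sqrt r$ disjoint return paths.
\end{lemma}

\begin{proof}
Let $X$ be a well-linked set of even size $n$. For each bisection of $X$ choose $n/2$ disjoint paths across it in each direction; one direction defines a matching. Let $G$ be the union of these paths, with multiplicities, over the bisections given by~\cite{KRV}. It is Eulerian and strongly connected, with outdegrees at most $\Delta=O(\log^2n)$. Let $d(Z)$ be the number of edges leaving $Z$, which equals the number entering it.

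Call $Z$ \emph{light} if $|Z\cap X|\le n/2$; in this case $|Z\cap X|\le4d(Z)$. Let $\kappa(S)$ be the least $d(Z)$ over the light sets $Z\supseteq S$, or $\infty$ if there is none. Let $N=\Delta\cdot\poly(r)$, and let $n\le\poly(r)$ exceed a large power of $N$. Then all unions of light sets formed below are light, and $\kappa$ is submodular on the sets to which we apply this.

There is a path $P$ with $\kappa(P)\ge n/16$. Indeed, stop a depth-first search when the set $Y$ of finished vertices contains half of $X$, and let $P$ be the stack. All edges leaving $Y$ end on $P$. For light $Z\supseteq V(P)$ this gives $d(Y\smallsetminus Z)\le d(Z)$, and so $n/2\le8d(Z)$.

Cut $P$ greedily into subpaths with $N\le\kappa\le2N$, and join consecutive pairs of them to \emph{segments}. What is left over has $\kappa\le3N$. By submodularity we can successively choose $\lceil\sqrt n\rceil$ segments, each of which increases $\kappa$ of the union. Any $a$ chosen segments then have a union with $\kappa\ge a$. So a light set $Z$ contains at most $d(Z)$ of them and meets at most $3d(Z)$.

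We build a light set $U$ with $d(U)=\kappa(U)$ in $4k^2$ steps, starting from the empty set. Each step will increase $d(U)$ by at most $4N$. Put $\beta:=20k^2N$. For each chosen segment $S$ let $Z_S$ attain $\kappa(U\cup S)\le\beta$. Since $Z_S$ meets at most $3\beta$ chosen segments, we can select $\rho:=2\beta+1$ of them none of which meets the set of another. Let $Z_S^\circ$ consist of the vertices that lie in $Z_S$ and in no other of these $\rho$ sets, and let $T_a$ consist of those in at least $a$ of the sets. Counting the contribution of each edge shows that
\[
\sum_Sd(Z_S)\ \ge\ \sum_Sd(Z_S^\circ)+\sum_{a=3}^\rho d(T_a)\ \ge\ \sum_S\kappa(S)+(\rho-2)\kappa(U).
\]
As $\rho>2\kappa(U)$, some $S$ has $\kappa(U\cup S)=\kappa(U)+\kappa(S)$. Let $Z$ attain $\kappa(S)$. Then $d(U\cup Z)\ge d(U)+d(Z)$. So $Z$ is disjoint from $U$, no edge joins them, and we can replace $U$ by $U\cup Z$.

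The vertices reachable in $G[Z]$ from the second half of $S$ form a light set, so they send at least $N$ edges out of $Z$. Similarly, at least $N$ edges enter $Z$ at vertices that reach the first half of $S$ in $G[Z]$. Thus our $4k^2$ sets $Z$ are junctions for $H:=G-U$, with $N$ edges of each kind.

Take two of them, $Z$ and $Z'$. Suppose that there are no $N$ edge-disjoint paths that start with the $N$ edges out of $Z$, run through $H$, and end with the $N$ edges into $Z'$. Then some partition $(Y,\bar Y)$ of $V(H)$ satisfies $a+e(Y,\bar Y)+b<N$. Here $a$ counts those edges out of $Z$ that end in $\bar Y$, and $b$ counts those edges into $Z'$ that start in $Y$. Both $d(Y)$ and $d(\bar Y)$ are at most $N+d(U)$. If $Y$ is light, then $d(U\cup Y)\ge d(U)$ gives $e(Y,\bar Y)\ge e(U,Y)\ge N-a$. If $\bar Y$ is light, then similarly $e(Y,\bar Y)\ge N-b$. Both are impossible. So by~(M) there are $N/\Delta$ disjoint $A_Z$--$B_{Z'}$ paths in $H$.

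Lemma~\ref{lem:junction} now gives an $r$-fence. Suppose that a set $Y$ with $d(Y)<r$ contains the last but none of the first vertices of its lines. Each last vertex sends an edge to $U$. So if $Y$ is light, then $d(U\cup Y)\le d(U)-r+d(Y)<d(U)$, a contradiction. If its complement is light we argue in the same way with the first vertices. Hence there are $r$ edge-disjoint return paths, and by~(M) there are $r/2\Delta\ge\sqrt r$ disjoint ones.
\end{proof}

\subsection{Splitting the digraph}

We next make the return paths minimal with respect to the fence, as in~\cite{KK}.

\begin{lemma}\label{lem:split}
Let $\ell=2p\ge80k^2$ and $r\ge20\ell^2$. Suppose that $D$ contains an $r$-fence $\Phi$ with $\ell$ disjoint return paths. Then there are a set $Y$ of vertices, a set $E^-$ of $p$ edges entering $Y$ and a set $E^+$ of $p$ edges leaving $Y$ such that the following hold for all $I\subseteq E^-$ and $O\subseteq E^+$ with $|I|=|O|$.
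\begin{enumerate}
\item $D[Y]$ contains $|I|$ walks of congestion at most $5$ from heads of $I$ to tails of $O$.
\item There are $|I|$ walks of congestion at most $5$ from tails of $O$ to heads of $I$ with no inner vertex in $Y$.
\item $D-Y$ contains a $(p,1)$-fence whose lines end at the tails of $E^-$, and at least $p/5$ disjoint paths from heads of $E^+$ to first vertices of its lines.
\end{enumerate}
\end{lemma}

\begin{proof}
In the union of $\Phi$ and the return paths, choose a bundle $R_1,\dots,R_\ell$ with the same first and last vertices and as few edges outside $\Phi$ as possible. It has congestion at most $4$. Apply Lemma~\ref{lem:potential}(1) in $G:=\Phi\cup\bigcup_jR_j$. Every edge of $G$ outside $\Phi$ increases $\pi$. The edges of $G$ leaving $Y_\theta:=\{v:\pi(v)\le\theta\}$ lie on the $R_j$, at most one on each. Divide $\Phi$ into $10\ell$ consecutive \emph{runs} of at least $2\ell$ rounds, and disregard the first and the last.

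Fix $\theta$, and set aside the at most $3\ell$ runs that contain the tail of an edge leaving $Y_\theta$ or are next to one that does. If a remaining run meets $Y_\theta$, then all exits of the next run lie in $Y_\theta$. Some line never leaves $Y_\theta$, so every remaining run after these two lies in $Y_\theta$. Thus all but $3\ell+2$ runs fall into two classes: \emph{early} runs, which avoid $Y_\theta$, followed by \emph{late} runs, which lie in $Y_\theta$. Let $\theta$ be least such that there is a late run, and put $Y:=Y_\theta$.

Suppose there is no early run. Then two runs $J_1$ and $J_2$, in this order, lie in the level $\theta$. The part of $R_j$ in this level is a path in $\Phi$. So $R_j$ avoids one of the two runs, or it first meets $J_2$ in an entry. In the second case we stop it there. Extending along the lines, we obtain from each $R_j$ a clean return walk of $J_1$ or of $J_2$. Half of these belong to the same run, which contradicts Lemma~\ref{lem:close}.

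So there are an early run $J'$ and a late run $J$. Let $\alpha_j$ be the part of a line from the exit of $J$ to the first vertex of $R_j$. Let $\beta_j$ be the part of a line from the last vertex of $R_j$ to the entry of $J'$. Suppose that $\alpha_j$ leaves $Y$, by an edge of $R_i$ say. Follow $\alpha_j$ through this edge, then $R_i$, and then a line to the entry of $J$. This is a clean return walk of $J$, and different $j$ give different $i$. So by Lemma~\ref{lem:close} fewer than $20k^2$ of the $\alpha_j$ leave $Y$. Symmetrically, fewer than $20k^2$ of the $\beta_j$ leave $Y$. Hence for $p$ values of $j$ the walk $\alpha_jR_j\beta_j$ leaves $Y$ exactly once and never enters it. Let $E^+$ consist of their leaving edges.

There are $p$ consecutive lines that never leave $Y$. Each enters $Y$ once, between $J'$ and $J$; let $E^-$ consist of these edges. Combining these lines and walks with~(R) in $J$ gives~(1), and with~(R) in $J'$ gives~(2). For~(3), take the last round of $J'$ on the $p$ lines and extend them to the tails of $E^-$. Then use~(R) in the earlier rounds of $J'$, and apply~(M).
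\end{proof}

The paths in~(3) may cross the fence arbitrarily. We control this by a truncation in the manner of a stable matching~\cite{GS}.

\begin{lemma}\label{lem:stable}
Suppose that a digraph contains a $(p,1)$-fence and at least $p/5$ disjoint paths, the \emph{feeders}, ending at first vertices of its lines. If $p\ge\poly(a,N)$, then it has $a$ disjoint subdigraphs in each of which the first vertices of $N$ feeders all reach the last vertices of the same $N$ lines.
\end{lemma}

\begin{proof}
Put $\beta:=40N$, $n:=\lfloor p/\beta\rfloor$ and $d:=160\beta N$. Take $n$ disjoint subfences on $\beta$ consecutive lines each, the \emph{bands}. Keep the feeders that end in a band; there are between $4Nn$ and $\beta n$ of them. Order each band topologically.

Given a final segment of each band, truncate each feeder to its shortest initial segment that meets $d$ of them, or leave it whole if there is none. Given initial segments of the feeders, truncate each band to a final segment in the same way. Both maps reverse inclusion, so their composition has a fixed point. Let $\Gamma$ be the bipartite intersection graph of the resulting truncations. Its degrees are at most $d$, and every feeder or band of smaller degree is whole. We find $n/40$ bands for each of which the truncations within distance $2$ of it in $\Gamma$ contain a subdigraph as required. If $n\ge80ad^5$, then $a$ of these bands have pairwise distance at least $6$, and their subdigraphs are disjoint.

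Suppose that $\Gamma$ has at most $dn/20$ edges. Then at most $n/20$ bands and $n/20$ feeders are not whole. So at least $2Nn$ whole feeders end in whole bands, and at least $n/20$ whole bands receive $N$ of them. These bands will do.

Otherwise choose a common vertex, a contact, for each edge of $\Gamma$. Call a contact \emph{good} if it can be reached in its band from $N$ contacts and is followed on its feeder by $N$ contacts. A band is a union of at most $3\beta$ paths, so at most $3\beta Nn+\beta Nn=dn/40$ contacts are not good. Hence at least $n/40$ bands have a good contact. Such a contact is reached from $N$ feeders, and it reaches the last vertex of a line in each of $N$ bands.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:DGT}}

\begin{proof}[Proof of Theorem~\ref{thm:DGT}]
Choose $N$, $p$ and $r$, in this order, as sufficiently large powers of $k$. Suppose that $D$ has directed tree-width at least $\poly(r)$. Lemmas~\ref{lem:first} and~\ref{lem:split} give $Y$, $E^-$ and $E^+$. By Lemma~\ref{lem:split}(3) and Lemma~\ref{lem:stable}, $H:=D[Y]$ has $4k^2$ disjoint junctions, each with $N$ edges from $E^+$ and $N$ edges from $E^-$. By Lemma~\ref{lem:split}(1) and~(M), there are $N/5$ disjoint $A_Z$--$B_{Z'}$ paths in $H$ for any two of them. So by Lemma~\ref{lem:junction}, $H$ contains a $20k^2$-fence from heads of $E^-$ to tails of $E^+$. By Lemma~\ref{lem:split}(2), this fence has $20k^2$ clean return walks of congestion at most $5$. This contradicts Lemma~\ref{lem:close}.
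\end{proof}

\end{document}
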